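\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\un}{\underline}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathscr A}
\newcommand{\cD}{\mathscr D}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\diam}{diam}
\newcommand{\defn}[1]{\par\medskip\noindent{\sc #1:}}

\title[One-to-one symbolic dynamics for flows]{One-to-one symbolic dynamics for all hyperbolic measures of a flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
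We code all hyperbolic measures of a $C^{1+\beta}$ vector field on a closed manifold, in any dimension and with zeros allowed, by a single locally compact topological Markov flow. The coding is one-to-one on the regular set, it has any prescribed subexponential modulus of continuity, and its irreducible components correspond bijectively to the homoclinic classes of measures. For each $\chi>0$, the same construction gives a H\"older coding of exactly the $\chi$--hyperbolic measures. The earlier codings of these flows are finite-to-one and need $\chi>0$. An example shows that our regularity and injectivity statements are optimal. The results also hold for diffeomorphisms, where they answer questions of Buzzi.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth closed Riemannian manifold of dimension at least two, and let $\vf=\{\vf^t\}_{t\in\R}$ be the flow of a $C^{1+\beta}$ vector field $X$, where $\beta>0$. The field may vanish, and we put $M_0=\{X\neq0\}$. Our aim is a symbolic model for the whole non-uniformly hyperbolic part of $\vf$, in which each measure appears exactly once. Let $\chi\geq0$.

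\defn{$\chi$--hyperbolic measure} An invariant probability measure $\mu$ is {\em $\chi$--hyperbolic} if $\mu(M_0)=1$ and, almost everywhere, no Lyapunov exponent of $d\vf^t$ on $TM/\R X$ belongs to $[-\chi,\chi]$. When $\chi=0$, we just say {\em hyperbolic}.

\begin{maintheorem}
Let $X$ be a $C^{1+\beta}$ vector field on a closed manifold $M$. Fix $\chi\geq0$ and a sequence $g(n)\geq0$ with $g(n)/n\to0$. There are a locally compact topological Markov flow $(\Sigma_r,\sigma_r)$ and a continuous map $\pi_r:\Sigma_r\to M_0$, with $\pi_r\circ\sigma_r^t=\vf^t\circ\pi_r$ for all $t$, such that:
\begin{enumerate}[{\rm (1)}]
\item Writing $\pi(\un v)=\pi_r(\un v,0)$, there is $C>0$ such that, if $v_i=v'_i$ for $|i|\leq n$, then
$$
|r(\un v)-r(\un v')|+\frac{d_M(\pi(\un v),\pi(\un v'))}{|X(\pi(\un v))|}\leq Ce^{-\chi n\inf r-g(n)}.
$$
In particular, $r$ and $\pi_r$ are H\"older continuous when $\chi>0$.
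\item Every $\chi$--hyperbolic measure is carried by $\pi_r[\Sigma_r^\#]$, and every invariant probability measure of $\sigma_r$ projects to a $\chi$--hyperbolic measure.
\item $\pi_r$ is one-to-one on $\Sigma_r^\#$.
\end{enumerate}
If local compactness is not required, then $\pi_r$ can be taken one-to-one on all of $\Sigma_r$.
\end{maintheorem}

Here $\Sigma_r^\#$ is the regular set, which has full measure for every invariant probability measure. The symbolic terminology is recalled in Section \ref{ss.prelim}.

Buzzi, Crovisier \& Lima \cite{BCL} built, for each $\chi>0$, a finite-to-one H\"older coding of the $\chi$--hyperbolic measures of a non-singular three dimensional flow. Their theorem was extended to any dimension by Lima, Mongez \& Nascimento \cite{LMN}, and then to fields with zeros by Li \& Liu \cite{LL} and, independently, by Buzzi, Crovisier, Lima, Luo \& Yang \cite{BCLLY}. The Main Theorem strengthens these results in three ways: the coding is {\em one-to-one}; the value $\chi=0$ is allowed, so that one coding serves {\em all} hyperbolic measures; and the coded measures are exactly the $\chi$--hyperbolic ones. For $\chi=0$ and $g(n)=\sqrt n$, the roof function and the lifts of H\"older functions still have summable variations.

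\begin{corollary}\label{c.bijection}
The map $\pi_r$ induces an entropy-preserving bijection from the invariant probability measures of $\sigma_r$ onto the $\chi$--hyperbolic measures. It also induces a bijection, preserving least periods, from the closed orbits of $\sigma_r$ onto the $\chi$--hyperbolic closed orbits of $\vf$.
\end{corollary}

The works just cited show that the $\chi$--hyperbolic measures of a homoclinic class lift to some common irreducible component. For our codings, classes and components match exactly.

\begin{theorem}\label{t.homoclinic}
For both codings of the Main Theorem, two ergodic $\chi$--hyperbolic measures lift to the same irreducible component if and only if they are homoclinically related.
\end{theorem}

The construction applies in discrete time as well.

\begin{theorem}\label{t.diffeo}
The Main Theorem and Theorem \ref{t.homoclinic} hold for $C^{1+\beta}$ diffeomorphisms of closed manifolds, with a topological Markov shift $\pi:\Sigma\to M$ in place of the Markov flow, and with the estimate $d_M(\pi(\un v),\pi(\un v'))\leq Ce^{-\chi n-g(n)}$ in {\rm (1)}.
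\end{theorem}

One could hope for H\"older continuity when $\chi=0$, or for a coding that is both locally compact and one-to-one everywhere. Neither is possible in general.

\begin{theorem}\label{t.optimal}
There is a $C^\infty$ diffeomorphism of the two-sphere such that neither it nor its suspension flow admits a H\"older coding of either of the following kinds:
\begin{enumerate}[{\rm (1)}]
\item finite-to-one on the regular set, whose image carries all hyperbolic measures;
\item locally compact and everywhere one-to-one, with image carrying all $\frac12$--hyperbolic measures.
\end{enumerate}
\end{theorem}

Symbolic dynamics for uniformly hyperbolic flows goes back to Ratner \cite{Rat} and Bowen \cite{Bow}. Besides \cite{BCL,LMN,LL,BCLLY}, the non-uniform results closest to ours are the following:
\begin{enumerate}[$\circ$]
\item Sarig \cite{Sar} for surface diffeomorphisms, and Ben Ovadia \cite{BO1} in higher dimension: finite-to-one codings for each $\chi>0$.
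\item Lima \& Sarig \cite{LS}: finite-to-one codings of a given measure of a three dimensional flow.
\item Boyle \& Buzzi \cite{BB}: a Borel construction that merges Sarig's codings as $\chi\to0$.
\item Buzzi \cite{Buz}: one-to-one H\"older codings of diffeomorphisms for each $\chi>0$, and a locally compact variant that is one-to-one on the regular set. His procedure does not preserve irreducibility. He also found the obstruction in Theorem \ref{t.optimal}(1), for surface diffeomorphisms.
\item Ben Ovadia \cite{BO2}: codings with summable variations for a class of orbits whose exponents may vanish.
\end{enumerate}
Question 3 of \cite{Buz} asks for a continuous finite-to-one, or even one-to-one, coding of all hyperbolic measures of a surface diffeomorphism. Theorem \ref{t.diffeo} provides it. It also provides, for each homoclinic class, the transitive one-to-one H\"older coding sought in Question 2. Theorem \ref{t.optimal}(2) shows that the codings of \cite[Theorem 1.1]{Buz} cannot always be made locally compact, which gives a negative answer to Question 4.

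\subsection{Method of proof}

We use none of the earlier codings, and we need neither Pesin charts nor the Bowen--Sina{\u\i} refinement. Instead, we first build disjoint open cells whose boundaries are approached slowly by typical orbits of all hyperbolic measures. Itineraries are then unique from the start, and the work is to give them a Markov structure. The steps are:
\begin{enumerate}[(1)]
\item Rescale the metric by $1/|X|$, so that the zeros of $X$ play no further role. This is Liao's scaling, as used in \cite{GY,LL,BCLLY}.
\item Construct open sets $O_m$, transverse to the flow, whose components have diameter at most $e^{-m}$ and which contain typical orbits with a large margin (Theorem \ref{t.separation}). This is the main step. One of its inductions is inspired by the nice sets of Rivera-Letelier \cite{RL} and the nested sets of Pinheiro \cite{Pin}. The conclusion is a quantitative relative of the small flow boundary property of Burguet \cite{Bur}.
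\item Take as cells the maximal components on which every vector grows, in the future or in the past, within a fixed number of returns. This is a finite time form of Ma\~n\'e's quasi-Anosov condition \cite{Man}. It makes sense for $\chi=0$.
\item Attach to each position of a sequence of cells a finite window that certifies it, and prove a shadowing lemma that realizes certified sequences as exact itineraries.
\item Use the windows as symbols. Local compactness is then obtained with two counters, modelled on Sarig's parameters $p^s,p^u$ \cite{Sar}.
\end{enumerate}
Step (2) also produces one Poincar\'e section whose boundary is approached subexponentially for all hyperbolic measures (Proposition \ref{p.section}). The existence of such a section is left open in \cite[\S1.1]{BCL}. Ours consists of open subsets of transverse discs, and we do not claim that its boundary is smooth.

\subsection{Preliminaries}\label{ss.prelim}

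A {\em topological Markov shift} $\Sigma$ is the set of bi-infinite paths $\un v=\{v_n\}$ on a countable oriented graph, with the left shift $\sigma$ and the distance $\exp(-\inf\{|n|:v_n\neq v_n'\})$. It is {\em locally compact} when all ingoing and outgoing degrees are finite. Its {\em irreducible components} are the shifts defined by the strongly connected components of the graph that contain a cycle. The {\em regular set} $\Sigma^\#$ consists of the paths in which some vertex occurs for infinitely many $n>0$, and some vertex for infinitely many $n<0$.

\defn{Topological Markov flow} Given a continuous $r:\Sigma\to\R$, bounded away from $0$ and $\infty$, it is the suspension flow $\sigma_r$ on $\Sigma_r=\{(\un v,t):0\leq t<r(\un v)\}$, with the Bowen--Walters metric \cite{BW}. Its regular set $\Sigma_r^\#$ and its irreducible components are the suspensions of those of $\Sigma$.

\medskip
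A {\em H\"older coding} of $\vf$ is a semiconjugacy $\pi_r:\Sigma_r\to M$ such that $r$ and $\pi=\pi_r(\cdot,0)$ are H\"older continuous. Then $\pi_r$ is H\"older continuous too, by the argument of \cite[Lemma 5.9]{LS}.

\subsection{Standing assumptions}

We take $\beta\leq1$ and write $f=\vf^1$. Replacing $g$ by the least concave majorant of $g(n)+\sqrt n$, we assume that $g$ is non-decreasing, subadditive and unbounded.

\section{Transverse discs and Pesin blocks}\label{s.discs}

This section collects the standard material that we need:
\begin{enumerate}[(1)]
\item a metric on $M_0$ and a family of transverse discs with uniform geometry;
\item three facts from hyperbolic theory.
\end{enumerate}
The two lemmas below are proved in Appendix \ref{a.proofs}.

\subsection{The rescaled metric and the discs}

For $x\in M_0$ and $v\in T_xM$, let $\|v\|=|v|/|X(x)|$. Let $d$ be the associated length distance on $M_0$. The flow has unit speed for $d$, and $d\vf^t$ is an isometry on $\R X$.

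\begin{lemma}\label{l.metric}
For every large enough $L\geq2$:
\begin{enumerate}[{\rm (G1)}]
\item $\log|X|$ is $L$--Lipschitz and $\vf^t$ is $e^{L|t|}$--Lipschitz, with respect to $d$.
\item On $\{\|v\|\leq1/L\}$, the map $\exp_x$ is $2$--bi-Lipschitz, its image contains the $d$--ball of radius $1/2L$ about $x$, and
$\|\exp_{fx}^{-1}f(\exp_xv)-df_xv\|\leq L\|v\|^{1+\beta}$. The same holds for $f^{-1}$.
\end{enumerate}
\end{lemma}

Let $E=\R^{\dim M-1}$. Each disc $D_j$ below is identified with the open ball of radius $6\rho$ in $E$. We write $D_j(s)$ for the concentric ball of radius $s$, $|y-y'|$ for the Euclidean distance, and $B(y,s)$ for Euclidean balls within the disc of $y$.

\begin{lemma}\label{l.discs}
There are $\rho,c>0$ and a locally finite family of disjoint discs $D_j\subset M_0$, with union $\cD$, such that for every large enough $L$:
\begin{enumerate}[{\rm (D1)}]
\item The coordinates on $D_j$ are $2$--bi-Lipschitz for $d$. If $x\neq y\in D_j$, then $\exp_x^{-1}y$ and $T_xD_j$ make angles at least $\pi/4$ with $\R X(x)$.
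\item Visits of an orbit to $\cD$ are at least $c$ apart in time, and every open orbit segment of duration $1$ meets some $D_j(2\rho)$.
\item If $y\in D_i(3\rho)$ and $\vf^ty\in D_j(3\rho)$ with $|t|\leq1$, then the holonomy along this segment is defined on $B(y,1/L)$. It is $L$--bi-Lipschitz, its derivative has $\beta$--H\"older constant at most $L$, and its transit time is $L$--Lipschitz.
\item A point at distance $\delta\leq1/L$ from $p\in\overline{D_j(3\rho)}$ flows to $\overline B(p,L\delta)$ at some time in $[-1,1]$.
\end{enumerate}
\end{lemma}

We fix $L$ satisfying both lemmas.

\subsection{Pesin blocks}

If $\mu$ is invariant and $\mu(M_0)=1$, then
\begin{equation}\label{e.speed}
\log|X(\vf^tx)|=o(|t|)\quad\text{for $\mu$--a.e. }x.
\end{equation}
Indeed, the increments are bounded, so $\frac1t\log|X(\vf^tx)|$ converges by Birkhoff's theorem, and the limit is zero by recurrence. Hence the rescaling does not change Lyapunov exponents.

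\defn{Pesin block $\Lambda(\lambda,\ve,K)$} It is the closed subset of $M_0$ of points $x$ whose orbit has an invariant splitting $E^-\oplus\R X\oplus E^+$ such that the projections $P^-,P^0,P^+$ at $\vf^tx$ satisfy, for all $t\in\R$ and $s\geq0$,
$$
\|d\vf^sP^-\|,\ \|d\vf^{-s}P^+\|\leq Ke^{\ve|t|-\lambda s},\qquad\|P^0\|\leq Ke^{\ve|t|}.
$$

\defn{Special orbit} It is either a hyperbolic closed orbit, or an orbit of transverse intersection of $W^u(p)$ and $W^s(q)$, where $p,q$ are hyperbolic closed orbits of the same index. It is {\em $\lambda$--special} if these closed orbits are $\lambda$--hyperbolic.

\medskip
We use the following classical facts. For the first two, see \cite{BP}.
\begin{enumerate}[(P1)]
\item If $\mu$ is ergodic and $\lambda$--hyperbolic with $\lambda>0$, then for every $\ve>0$ almost every point belongs to $\Lambda(\lambda,\ve,K)$ for some $K$.
\item If $\mu$ is hyperbolic, then for a.e. $x$ the set $W^{ss}(x)$ of points $y$ with $d_M(\vf^tx,\vf^ty)\to0$ exponentially as $t\to+\infty$ is an immersed $C^1$ manifold of dimension $\dim E^-$, and its tangent vectors are exponentially contracted. Its saturation by the flow is denoted by $W^s(x)$. Reversing time gives $W^u(x)$.
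\item There are countably many special orbits, and their closures are uniformly hyperbolic. A $\lambda$--special orbit is contained in $\Lambda(\lambda,0,K)$ for some $K$.
\end{enumerate}

\section{A separation theorem}\label{s.separation}

With the discs $\cD$ fixed, we now prove the result on which the rest of the paper depends. It does not involve $\chi$ or $g$.

\begin{theorem}[Separation]\label{t.separation}
There are open subsets $O_1\supset O_2\supset\cdots$ of $\cD$ such that:
\begin{enumerate}[{\rm (1)}]
\item {\sc Small components:} Every connected component of $O_m$ has Euclidean diameter at most $e^{-m}$.
\item {\sc Large margins:} Let $\mu$ be ergodic, hyperbolic and not periodic. For $\mu$--a.e. $x$ there is $C=C(x)$ such that, for every $R>0$ and all large $m$,
$$
B(y,e^{-Cm})\subset O_m\quad\text{whenever }y=\vf^tx\in\cD\text{ and }|t|\leq Rm.
$$
\item {\sc Special orbits:} Every point of $\cD$ on a special orbit belongs to all the $O_m$.
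\end{enumerate}
\end{theorem}

In this section, a {\em block} is a set $\Lambda=\Lambda(\lambda,\ve,K)$ with $1/\lambda,K\in\N$ and $\ve=\beta\lambda/100$. Unless stated otherwise, diameters refer to $d$. For $T\in\N$, let $d_T(x,y)=\max_{|n|\leq T}d(f^nx,f^ny)$.

\subsection{Iterates of connected sets}

\begin{lemma}\label{l.tube}
For each block $\Lambda$ there is $\xi_0>0$ such that the following holds for all large $T$, with $\eta=e^{-\lambda T/2}$. Let $b\in[2T,3T]$ be an integer and $0<\xi\leq\xi_0$. If $\Gamma$ is connected, $f^b\Gamma$ meets $\Lambda$, $\diam\Gamma\leq\eta$ and $\diam f^b\Gamma\leq\xi$, then
$$
\diam f^n\Gamma\leq32K\big(\eta e^{3\ve T}+\xi e^{-\lambda(b-n)/2}\big),\qquad0\leq n\leq b.
$$
The same holds for $f^{-1}$.
\end{lemma}

\begin{proof}
Take $x\in\Gamma$ with $f^bx\in\Lambda$, and put $p_n=8K(\eta e^{3\ve T}+\xi e^{-\lambda(b-n)/2})$ and $K_n=Ke^{\ve(b-n)}$. If $\xi_0$ is small and $T$ is large, then $p_n<1/L$ and
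$$
\sum_{m=1}^bK_mLp_m^\beta\leq8K^2L\Big(3Te^{6\ve T}\eta^\beta+\xi^\beta\sum_{k\geq0}e^{(\ve-\beta\lambda/2)k}\Big)\leq\frac18.
$$
Let $\Gamma_0$ be the set of $y\in\Gamma$ such that $f^ny=\exp_{f^nx}v_n$ with $\|v_n\|\leq p_n$ for $0\leq n\leq b$. It contains $x$ and is closed in $\Gamma$. For $y\in\Gamma_0$, the errors $e_m=v_m-df\,v_{m-1}$ satisfy $\|e_m\|\leq Lp_m^{1+\beta}$. With $Q=P^-+P^0$, we have
$$
v_n=df^nQv_0+df^{n-b}P^+v_b+\sum_{m=1}^ndf^{n-m}Qe_m-\sum_{m=n+1}^bdf^{n-m}P^+e_m.
$$
Since $\|v_0\|\leq2\eta$ and $\|v_b\|\leq2\xi$, the first two terms contribute at most $p_n/2$. We have $p_m\leq p_n$ for $m\leq n$, and $e^{-\lambda(m-n)}p_m\leq p_n$ for $m>n$. So the sums contribute at most $2p_n\sum K_mLp_m^\beta\leq p_n/4$. Thus $\|v_n\|\leq\frac34p_n$, which shows that $\Gamma_0$ is open in $\Gamma$. Hence $\Gamma_0=\Gamma$ and $\diam f^n\Gamma\leq4p_n$.
\end{proof}

\subsection{Patterns and chains}

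Given a block $\Lambda$, fix $n_*$ with $160Ke^{-\lambda n_*/2}\leq\frac12$.

\defn{Gate} A {\em gate} for $\Lambda$ is an open set $U\subset M_0$ together with a number $0<\zeta\leq\xi_0/5$, such that $\diam U\leq\zeta$ and the closed $2\zeta$--neighborhood $\widehat U$ of $U$ is disjoint from $f^k\widehat U$ for $1\leq k\leq n_*$.

\medskip
Every non-periodic point of $M_0$ lies in a gate. For each block, select countably many gates that cover these points. A {\em pattern} is a triple $(\Lambda,\zeta,\{F_T\}_{T\in\N})$ of one of two kinds:
\begin{enumerate}[$\circ$]
\item For a selected gate $(U,\zeta)$ of $\Lambda$, let $F_T$ be the set of $x\in\cD$ such that $f^bx$ and $f^{-b'}x$ belong to $\Lambda\cap U$ for some integers $b,b'\in[2T,3T]$.
\item For $z\in\cD$ on a special orbit, let $\Lambda$ be a block containing this orbit, $\zeta=\xi_0/5$ and $F_T=\{z\}$.
\end{enumerate}
There are countably many patterns.

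\defn{$T$--chain} A {\em $T$--chain} of a pattern is a path in one disc $D_j$ which is a concatenation of finitely many paths, called {\em pieces}, each starting at a point of $F_T$ and having $d_{3T}$--diameter at most $\zeta$.

\medskip
The next lemma says that a chain cannot travel far, however many pieces it has.

\begin{lemma}\label{l.chain}
For each pattern there is $T_0$ such that, if $T\geq T_0$, every $T$--chain has $d_T$--diameter at most $e^{-\lambda T/4}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a $T$--chain, with $T$ large. Put $\eta=e^{-\lambda T/2}$ and $\eta'=\eta e^{4\ve T}$. We first assume that $\diam\Gamma\leq\eta$.

\medskip\noindent
{\sc Claim 1:} There is $b\in[2T,3T]$ such that $f^b\Gamma$ meets $\Lambda$ and $\diam f^b\Gamma\leq5\zeta$.

\smallskip
For a pattern of the second kind all pieces contain $z$, and $b=2T$ works. For the first kind, choose for the $i$--th piece a time $b_i\in[2T,3T]$ at which its starting point visits $\Lambda\cap U$. If $\Gamma'$ is a run of consecutive pieces, let $b(\Gamma')$ be the least of their times. We show that $f^{b(\Gamma')}\Gamma'\subset\widehat U$, by induction on the number of pieces. This suffices, as $\diam\widehat U\leq5\zeta$.

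Let $b=b(\Gamma')$. The pieces with $b_i=b$ are sent by $f^b$ within distance $\zeta$ of $U$. Let $\Gamma''$ be a maximal run of the other pieces, and $b''=b(\Gamma'')>b$. By induction, $f^{b''}\Gamma''\subset\widehat U$. The run $\Gamma''$ shares a point $y$ with a piece of time $b$. Both $f^by$ and $f^{b''}y$ lie in $\widehat U$, so $b''-b>n_*$. Lemma \ref{l.tube} now gives
$$
\diam f^b\Gamma''\leq32K(\eta e^{3\ve T}+5\zeta e^{-\lambda n_*/2})\leq\zeta.
$$
As $f^by$ is within $\zeta$ of $U$, we get $f^b\Gamma''\subset\widehat U$. This completes the induction.

\medskip\noindent
{\sc Claim 2:} The $d_T$--diameter of $\Gamma$ is at most $\eta'/2$.

\smallskip
By Claim 1 and Lemma \ref{l.tube}, $\diam f^n\Gamma\leq32K(e^{3\ve T}+5\zeta)\eta\leq\eta'/2$ for $0\leq n\leq T$. The definitions are symmetric in time, so the same holds for $-T\leq n\leq0$.

\medskip\noindent
{\sc Claim 3:} $\diam\Gamma<\eta$.

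\smallskip
Let $x\in F_T$ be the starting point of $\Gamma$, let $y\in\Gamma$, and write $f^ny=\exp_{f^nx}v_n$. By Claim 2, $\|v_n\|\leq\eta'$ for $|n|\leq T$. At these times, the estimates defining $\Lambda$ hold along the orbit of $x$ with constant $Ke^{4\ve T}$. With $e_m=v_m-df\,v_{m-1}$, we have $P^-v_0=df^TP^-v_{-T}+\sum_{-T<m\leq0}df^{-m}P^-e_m$. Therefore
$$
\|P^-v_0\|\leq Ke^{4\ve T}\big(e^{-\lambda T}\eta'+TL(\eta')^{1+\beta}\big)=o(\eta)\quad\text{as }T\to\infty,
$$
because $12\ve<\beta\lambda/2$. The same bound holds for $P^+v_0$. Since $x,y$ are in the same disc, (D1) gives $\|v_0\|\leq2(\|P^-v_0\|+\|P^+v_0\|)$. The claim follows.

\medskip
Now let $\Gamma$ be any $T$--chain. Its initial subpaths are $T$--chains, and their diameters vary continuously starting from zero. By Claim 3 they never equal $\eta$. So $\diam\Gamma<\eta$, and Claim 2 applies. Finally, $\eta'\leq e^{-\lambda T/4}$.
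\end{proof}

\subsection{Proof of Theorem \ref{t.separation}}

We let the patterns act at different scales. Enumerate them by $i\geq1$, with repetitions if necessary. (If there are none, take $O_m=\emptyset$.) Assign the $i$--th pattern to every $k\in\N$ that is an odd multiple of $2^{i-1}$. Using the data of the pattern assigned to $k$, put
$$
T_k=3^k,\qquad s_k=e^{-\lambda T_k/4},\qquad\varrho_k=e^{-(3L+1)T_k}\leq s_k.
$$
Call $k$ {\em active} if $T_k\geq T_0$, $\zeta\geq2/k$ and $2s_k\leq1/k$. For each pattern, all but finitely many of its indices are active. A {\em ball of order $k$} is a ball $B(x,\varrho_k)$ with $k$ active and $x\in F_{T_k}$.

\defn{The set $O_m$} It is the union of all balls whose order $k$ satisfies $s_k\leq e^{-m}/6$.

\medskip\noindent
{\em Proof of} (1). Take a finite sequence of balls, each meeting the next, and let $k$ be the least of their orders. We claim that the polygon through their centers has $d_{T_k}$--diameter at most $2s_k$, and argue by induction on the number of balls.

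Cut the polygon at the centers of order $k$. Each resulting piece consists of at most two edges of length less than $2\varrho_k$ and, possibly, the polygon of a shorter sequence with least order $l>k$. By (G1) and (D1), these edges have total $d_{3T_k}$--length at most $8e^{-T_k}\leq1/k$. Since $T_l\geq3T_k$, the shorter polygon has $d_{3T_k}$--diameter at most $2s_l\leq1/k$. So each piece has $d_{3T_k}$--diameter at most $\zeta$. Read in the two directions from one center of order $k$, the polygon is thus a union of two $T_k$--chains. Lemma \ref{l.chain} proves the claim.

Two points in one component of $O_m$ are joined by such a sequence of balls of $O_m$. The first and last centers are at Euclidean distance at most $4e^{-m}/6$, and all radii are at most $e^{-m}/6$. This gives (1).

\medskip\noindent
{\em Proof of} (3). The indices of the $i$--th pattern form an arithmetic progression. Hence there is $C_i$ such that, for all large $m$, one of its active indices satisfies $s_k\leq e^{-m}/6$ and $m\leq T_k\leq C_im$. For this index,
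\begin{equation}\label{e.margin}
B(y,e^{-(3L+1)C_im})\subset O_m\quad\text{for all }y\in F_{T_k}.
\end{equation}
Applied to the patterns of the second kind, this gives (3).

\medskip\noindent
{\em Proof of} (2). Almost every $x$ is non-periodic and lies in a block $\Lambda=\Lambda(\lambda,\ve,K)$. By Birkhoff's theorem, we may also assume that for every set $V\ni x$ from a countable basis of the topology, the $f$--orbit of $x$ visits $\Lambda\cap V$ with a positive limiting frequency in both time directions.

The block $\Lambda'=\Lambda(\lambda,\ve,2K)$ contains $\vf^{[0,1]}\Lambda$, and finitely many of its selected gates cover the arc $\vf^{[0,1]}x$. Choose $V$ so small that each $\vf^\alpha V$, $\alpha\in[0,1]$, is contained in one of these gates, say $U_\alpha$.

Fix $R$. Up to time $\pm(R+4)T$, the gaps between visits to $\Lambda\cap V$ are $o(T)$. So for $T$ large and $|n|\leq RT+1$, both $n+[2T,3T]$ and $n-[2T,3T]$ contain a visit. It follows that every $y=\vf^{n+\alpha}x\in\cD$ with $|n+\alpha|\leq RT$ belongs to the set $F_T$ of the gate $U_\alpha$. Only finitely many patterns occur here, and they do not depend on $R$. Thus \eqref{e.margin} gives (2). \qed

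\section{A Poincar\'e section and its cells}\label{s.cells}

From the sets $O_m$ we now obtain:
\begin{enumerate}[(1)]
\item a global section $S$ adapted to all hyperbolic measures;
\item a countable family $\cA$ of disjoint cells in $S$, which depends on $\chi$ and $g$.
\end{enumerate}

\subsection{The section}

Fix $m_0$ with $e^{-m_0}<\rho$.

\defn{The section $S$} It is the union of the discs $D_j(2\rho)$ and of all components of $O_{m_0}$ that meet them.

\medskip
The set $S$ is open in $\cD$ and contained in $\bigcup D_j(3\rho)$. Its boundary $\partial S$ in $\cD$ is disjoint from $O_{m_0}$. By (D2), the first return map $H:S\to S$ is a bijection, with return time $\tau\in[c,1]$. Let $\tau_k(y)$ be the time from $y$ to $H^ky$, for $k\in\Z$. The function $\tau_k$ is continuous at $y$ whenever the orbit segment from $y$ to $H^ky$ avoids $\partial S$. The flow on $M_0$ is the suspension of $(S,H,\tau)$, so its invariant probability measures correspond bijectively to those of $H$.

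\begin{proposition}\label{p.section}
Special orbits do not meet $\partial S$. For every hyperbolic measure, the orbit of almost every $x$ avoids $\partial S$ and satisfies $d(\vf^tx,\partial S)\geq e^{-o(|t|)}$.
\end{proposition}

\begin{proof}
The first statement follows from Theorem \ref{t.separation}(3), and it settles periodic measures. By ergodic decomposition, it remains to treat $x$ as in Theorem \ref{t.separation}(2). Fix $R$, and let $m$ be large with $Rm\geq|t|+1$. Suppose that $\vf^tx$ is at distance $\delta\leq1/L$ from $p\in\partial S$. By (D4), the orbit meets $\overline B(p,L\delta)$ at a time in $[t-1,t+1]$. As $p\notin O_m$, we get $L\delta\geq e^{-Cm}$. Since $R$ is arbitrary and $C$ does not depend on it, the result follows.
\end{proof}

For $y\in S$, let $h_y$ be the holonomy along the segment from $y$ to $Hy$. Put $A(y)=d(h_y)_y\in{\rm GL}(E)$, and let $A^k(y)$, $k\in\Z$, be the resulting cocycle over $H$. It represents $d\vf^{\tau_k(y)}$ on $TM/\R X$. If $\tau$ is continuous on a connected set $a\ni y$ of diameter less than $1/L$, then $H=h_y$ on $a$, by (D2).

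\subsection{Cells}

From now on, diameters are Euclidean. For $y\in S$ and $N\geq1$, consider the condition
\begin{equation}\tag{E$_N$}
|v|\leq\tfrac1{32}e^{-g(N)}\max_{k=\pm N}e^{-\chi|\tau_k(y)|}|A^k(y)v|\quad\text{for all }v\in E.
\end{equation}
Since $g(N)\leq Ng(1)$, we can fix $0<\theta<1/4L$ such that
\begin{equation}\label{e.theta}
L^{2N+1}(L\theta)^{\beta N}\leq\tfrac1{100}e^{-\chi N-g(N)}\quad\text{for all }N\geq1.
\end{equation}

\defn{Cell} A component $a\subset S$ of some $O_m$, $m\geq m_0$, is {\em good} if $\tau$ is continuous on $a$ and there is $N\geq1$ such that $\diam a\leq\theta^N$ and (E$_N$) holds at every point of $a$. The least such $N$ is denoted by $N(a)$. A {\em cell} is a good set that is maximal for inclusion.

\medskip
Any two components of the sets $O_m$ are nested or disjoint, and each is contained in finitely many others. Hence the cells form a countable family $\cA$ of disjoint open sets, and every good set lies in a cell.

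\begin{proposition}\label{p.cells}
Let $x\in S$ be either typical for an ergodic $\chi$--hyperbolic measure, or on a $\chi$--special orbit. Then each $x_n=H^nx$ belongs to a cell $w_n$, and the distance $\Delta_n$ from $x_n$ to $\partial w_n$ satisfies $\log\Delta_n=o(|n|)$. In the special case $\inf\Delta_n>0$, and near $\pm\infty$ the sequence $\{w_n\}$ agrees with the itineraries of the limiting closed orbits.
\end{proposition}

\begin{proof}
By (P1) and (P3), there is $\lambda>\chi$ such that for every $\ve>0$ the point $x$ lies in some $\Lambda(\lambda,\ve,K)$. Fix $R$, choose $\ve$ with $\ve(R+1)<(\lambda-\chi)c$, and let $|n|\leq RN$. A vector $v$ tangent to the disc at $x_n$ satisfies $\|v\|\leq2(\|P^-v\|+\|P^+v\|)$ and $P^\pm v=d\vf^{-\tau_{\pm N}}P^\pm(A^{\pm N}v)$. As $|\tau_{\pm N}|\geq cN$, we get
$$
|v|\leq16Ke^{\ve(R+1)N-(\lambda-\chi)cN}\max_{k=\pm N}e^{-\chi|\tau_k(x_n)|}|A^k(x_n)v|.
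$$
Since $g(N)=o(N)$, for all large $N$ and $|n|\leq RN$ the condition (E$_N$) holds at $x_n$ with $\frac1{64}$ in place of $\frac1{32}$.

Suppose that the orbit is special. It avoids $\partial S$, so $\tau$ is continuous and (E$_N$) holds on a neighborhood of $x_n$. By Theorem \ref{t.separation}(1) and (3), the component of $x_n$ in $O_m$ is good for large $m$. The same applies to the limiting closed orbits. These avoid $\partial S$, so $\{x_n\}$ is asymptotic to their $H$--orbits. As cells are open, the remaining assertions follow.

Now let $x$ be typical for a non-periodic measure. Put $m=bN$, where the large integer $b$ depends only on $L,\beta,\theta$. For $N$ large and $|n|\leq RN$, the ball $B(x_n,e^{-Cm})$ lies in a component $a\subset S$ of $O_m$, and $\diam a\leq e^{-m}\leq\theta^N$. For $y\in a$ and $|t|\leq N$, Proposition \ref{p.section} gives
$$
d(\vf^ty,\vf^tx_n)\leq2e^{LN-m}<e^{-N}\leq d(\vf^tx_n,\partial S).
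$$
So the functions $\tau_k$, $|k|\leq N$, are continuous on $a$, and there $H^k$ is a fixed composition of holonomies. By (D3), the oscillations of $\tau_{\pm N}$ and $A^{\pm N}$ on $a$ are at most $NL^{3N}e^{-\beta m}$, which tends to zero. Hence (E$_N$) holds on $a$, and $a$ is good.

We conclude that $\Delta_n\geq e^{-CbN}$ for $N$ large and $|n|\leq RN$. As $R$ is arbitrary, $\log\Delta_n=o(|n|)$.
\end{proof}

\section{Certificates and shadowing}\label{s.shadowing}

Typical orbits now have itineraries in $\cA^\Z$. In this section we go in the opposite direction, and give a local criterion for a sequence of cells to be an itinerary.

\subsection{Jumps}

Given $\un w\in\cA^\Z$, write $N_n=N(w_n)$ and $J(n)=[n-N_n,n+N_n]\cap\Z$. A {\em jump} is a move from $n$ to an element of $J(n)$. Let $J^k(n)$ be the interval of integers reached from $n$ in at most $k$ jumps. An $H$--orbit $\un y=\{y_n\}_{n\in\Z}$ {\em follows $\un w$ on $I$} if $y_n\in w_n$ for all $n\in I$.

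If $y_n\in w_n$ and $t_m=\tau_m(y_0)$, then any vectors $v_m\in E$, $m\in J(n)$, satisfy
\begin{equation}\label{e.local}
|v_n|\leq\tfrac1{32}e^{-g(N_n)}\max_{m\in J(n)}e^{-\chi|t_m-t_n|}|v_m|+L^{2N_n}\max_{m,m+1\in J(n)}|v_{m+1}-A(y_m)v_m|.
\end{equation}
This is (E$_N$) for $N=N_n$, combined with the fact that $|v_{n\pm N}-A^{\pm N}(y_n)v_n|$ is at most $NL^N$ times the last maximum.

\begin{lemma}\label{l.expansive}
If two orbits $\un y,\un y'$ follow $\un w$ on $J(n)$, then
\begin{equation}\label{e.jump}
|y_n-y_n'|\leq\tfrac1{16}e^{-g(N_n)}\max_{m\in J(n)}e^{-\chi|t_m-t_n|}|y_m-y_m'|.
\end{equation}
If they follow $\un w$ on $J^k(n)$, then $|y_n-y_n'|\leq16^{-k}$.
\end{lemma}

\begin{proof}
Let $v_m=y_m'-y_m$ and $N=N_n$. On each cell $H$ is a holonomy. So on $J(n)$ we have $|v_m|\leq L^N|v_n|\leq(L\theta)^N$, and $|v_{m+1}-A(y_m)v_m|\leq L(L\theta)^{\beta N}|v_m|$. Insert this in \eqref{e.local}, and use \eqref{e.theta} and $|t_m-t_n|\leq N$. This gives \eqref{e.jump}. The second statement follows by induction on $k$.
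\end{proof}

A family of intervals is {\em locally finite} if each integer lies in finitely many of them.

\begin{lemma}\label{l.slow}
Consider an ergodic shift-invariant probability measure on $\cA^\Z$ for which $\{J(n)\}_{n\in\Z}$ is almost surely locally finite. There is $\gamma>0$ such that, almost surely and for $|n|$ large, any sequence of jumps crossing the interval between $0$ and $n$, in either direction, has at least $\gamma|n|$ jumps.
\end{lemma}

\begin{proof}
Call $m$ {\em narrow} if every $J(i)$ containing $m$ has at most $b$ elements. For $b$ large, the narrow integers have a positive density, which we write as $2b\gamma$. The intervals $J(i)$ used by the jumps cover the interval between $0$ and $n$, and each contains at most $b$ narrow integers.
\end{proof}

\subsection{Certificates}\mbox{}

\defn{Certificate and window} A {\em certificate of depth $k\geq1$} for $\un w$ at $n$ is an orbit $\un y$ that follows $\un w$ on $J^k(n)$ and satisfies $\overline B(y_n,2^{-k})\subset w_n$. When a certificate exists, $k_n$ denotes the least possible depth, and the {\em window} of $n$ is $W_n(\un w)=J^{k_n}(n)$. We call $\un w$ {\em certified} if it has a certificate at every $n$.

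\medskip
The window is determined by the symbols that it contains:
\begin{equation}\label{e.stop}
\un w'=\un w\text{ on }W_n(\un w)\quad\Longrightarrow\quad W_n(\un w')\text{ exists and equals }W_n(\un w).
\end{equation}
Indeed, the two sequences have the same certificates at $n$ of each depth $k\leq k_n$.

\begin{proposition}[Shadowing]\label{p.shadowing}
If $\un w$ is certified and is a limit of periodic certified sequences, then exactly one orbit follows $\un w$ on $\Z$.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{l.expansive}. For each $m$, fix a certificate of depth $k_m$ at $m$, and let $c_m$ be its $m$--th point. We will find an orbit $\un x$ with $x_m\in\overline B(c_m,2^{-k_m})$ for all $m$.

It is enough to do this for periodic sequences. Indeed, for each $m$ the chosen certificate is also one of least depth for all sequences close to $\un w$. The closed balls are compact subsets of the cells, where $H$ is continuous, so a diagonal argument gives the general case. Assume then that $\un w$ has period $p$.

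\medskip\noindent
{\sc Step 1:} A pseudo-orbit.

\smallskip
Let $\bar k_m=\max\{k_n-j:m\in J^j(n)\}$ and $\delta_m=2^{-\bar k_m-1}$. These sequences are $p$--periodic and $\bar k_m\geq k_m$. If $m'\in J(m)$, then $\bar k_{m'}\geq\bar k_m-1$, that is, $\delta_{m'}\leq2\delta_m$. Also $4\delta_m\leq\diam w_m\leq\theta^{N_m}$. Thus $\delta_m\leq\frac1{16}$ and, by \eqref{e.theta},
\begin{equation}\label{e.delta}
L^{2N_m+1}\delta_m^\beta\leq\tfrac1{100}.
\end{equation}
The interval $J^{\bar k_m}(m)$ is contained in a window, so some orbit $\un y^m$ follows $\un w$ on it. Choose these orbits compatibly with the period, and put $z_m=y^m_m$. By Lemma \ref{l.expansive}, $|z_m-c_m|\leq16^{-k_m}$, hence
$$
\overline B(z_m,\delta_m)\subset\overline B(c_m,2^{-k_m})\subset w_m.
$$
If $m'\in J(m)$, then both $\un y^m$ and $\un y^{m'}$ follow $\un w$ on $J^{\bar k_m-1}(m')$. Therefore
\begin{equation}\label{e.pseudo}
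|y^m_{m'}-z_{m'}|\leq16^{1-\bar k_m}=256\delta_m^4\leq\delta_m^2.
\end{equation}
In particular $|Hz_m-z_{m+1}|\leq\delta_m^2$, and $H$ sends $w_m$ into the disc that contains $w_{m+1}$.

\medskip\noindent
{\sc Step 2:} The linearized problem.

\smallskip
On the space of $p$--periodic sequences in $E$, define $(\cL v)_m=v_{m+1}-A(z_m)v_m$ and two norms
$$
\|v\|_1=\max_m\frac{|v_m|}{\delta_m},\qquad\|e\|_2=\max_m\frac{L^{2N_m}}{\delta_m}\max_{m'\in J(m)}|e_{m'}|.
$$
Apply \eqref{e.local} at $m$ to the orbit $\un y^m$. For $m'\in J(m)$, we have $|v_{m'}|\leq2\delta_m\|v\|_1$ and, by \eqref{e.pseudo}, $|A(y^m_{m'})-A(z_{m'})|\leq L\delta_m^\beta$. With \eqref{e.delta}, this gives $\|v\|_1\leq(\frac1{16}+\frac1{50})\|v\|_1+\|\cL v\|_2$. So $\|v\|_1\leq2\|\cL v\|_2$. The space has finite dimension, hence $\cL$ is invertible.

\medskip\noindent
{\sc Step 3:} A fixed point.

\smallskip
For $\|v\|_1\leq1$, put $G(v)_m=H(z_m+v_m)-z_{m+1}-A(z_m)v_m$. Then $|G(v)_m|\leq\delta_m^2+L\delta_m^{1+\beta}\leq2L\delta_m^{1+\beta}$, so $\|G(v)\|_2\leq\frac8{100}$ by \eqref{e.delta}. Thus $\cL^{-1}G$ maps the closed unit ball of $\|\cdot\|_1$ continuously into itself. By Brouwer's theorem it has a fixed point $v$, and $x_m=z_m+v_m$ is the required orbit.
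\end{proof}

\section{A one-to-one coding}\label{s.coding}

It remains to organize certified sequences into a Markov shift. In this section we:
\begin{enumerate}[(1)]
\item build a first shift from the windows;
\item add counters to make it locally compact;
\item deduce the Main Theorem.
\end{enumerate}

\subsection{First coding}

Let $\cY$ be the set of certified $\un w$ whose windows $\{W_n\}_{n\in\Z}$ form a locally finite family. For $\un w\in\cY$, let $I_n(\un w)$ be the union of the windows that contain $n$. This finite interval contains $J(n)$. A window containing $n+1$ either contains $n$ or starts at $n+1$, and symmetrically. Hence both endpoints of $I_n$ are non-decreasing in $n$.

\defn{The graph $\mathscr G_1$} Let $u_n(\un w)$ be the word $(w_{n+i})_{i\in I_n-n}$, together with its index set. The vertices of $\mathscr G_1$ are the words $u_0(\un w)$, and its edges are the pairs $u_0(\un w)\to u_1(\un w)$, for $\un w\in\cY$.

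\begin{lemma}\label{l.markov}
The map $\un w\mapsto\{u_n(\un w)\}_{n\in\Z}$ is a bijection from $\cY$ onto the set of bi-infinite paths of $\mathscr G_1$.
\end{lemma}

\begin{proof}
The map is injective, since $u_n$ determines $w_n$. Given a path $\{u_n\}$, translate the word $u_n$ by $n$, so that it occupies an interval $I_n\ni n$. The endpoints of $I_n$ are non-decreasing, and consecutive words agree where they overlap. So all these words are restrictions of one sequence $\un w$. By \eqref{e.stop}, each $W_m(\un w)$ exists and is contained in $I_m$.

Suppose that $W_m(\un w)\subset I_n$ and $n+1\in W_m(\un w)$. Take $\un w'\in\cY$ with $u_n(\un w')=u_n$ and $u_{n+1}(\un w')=u_{n+1}$. By \eqref{e.stop}, $W_m(\un w')=W_m(\un w)$, so this window is contained in $I_{n+1}$. The same argument works with $n-1$. By induction starting from $n=m$, we get $W_m(\un w)\subset I_n$ for all $n\in W_m(\un w)$.

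Therefore $\un w\in\cY$ and $I_n(\un w)\subset I_n$. Conversely, $I_n$ is a union of windows of $\un w'$ that contain $n$, and by \eqref{e.stop} these are windows of $\un w$. Hence $u_n(\un w)=u_n$.
\end{proof}

\subsection{Second coding}

For a cell $a$, let $\ell(a)$ be the least $\ell\in\N$ such that $a$ contains a ball of radius $e^{-\ell}$ centered at a point where $|X|\geq e^{-\ell}$. For a vertex $u$ of $\mathscr G_1$, let $\ell(u)$ be its length plus the largest value of $\ell$ on its letters. The cells are disjoint, and the compact set $\{|X|\geq e^{-\ell}\}$ meets finitely many discs. So only finitely many vertices have $\ell(u)$ below a given bound.

\defn{The graph $\mathscr G_2$} Its vertices are the triples $(u,p^+,p^-)$, with integers $p^\pm\geq\ell(u)$. There is an edge $(u,p^+,p^-)\to(u',q^+,q^-)$ when $u\to u'$ in $\mathscr G_1$ and
$$
p^+=\max\{\ell(u),q^+-1\},\qquad q^-=\max\{\ell(u'),p^--1\}.
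$$

\begin{lemma}\label{l.counters}
All degrees of $\mathscr G_2$ are finite. A regular path of $\mathscr G_2$ is determined by its first coordinates, through
\begin{equation}\label{e.counters}
p_n^\pm=\sup_{k\geq0}\big(\ell(u_{n\pm k})-k\big).
\end{equation}
Conversely, this formula lifts to $\mathscr G_2$ every path of $\mathscr G_1$ with $\ell(u_n)=o(|n|)$.
\end{lemma}

\begin{proof}
Along an edge, $\ell(u')\leq q^+\leq p^++1$, and $q^-$ is determined by $u'$ and $p^-$. So outgoing degrees are finite, and the same goes for ingoing degrees. Along a path, $p_n^+$ is the maximum of $p^+_{n+j}-j$ and of the numbers $\ell(u_{n+k})-k$, $0\leq k<j$. If the path is regular, then $p^+_{n+j}-j\to-\infty$ along a subsequence. This gives \eqref{e.counters} for $p^+$, and $p^-$ is symmetric. The last statement is immediate.
\end{proof}

\begin{lemma}\label{l.lift}
For $x$ as in Proposition \ref{p.cells}, the itinerary $\un w$ belongs to $\cY$ and $\ell(u_n(\un w))=o(|n|)$. If the orbit is special, its paths in $\mathscr G_1$ and $\mathscr G_2$ agree near $\pm\infty$ with those of the limiting closed orbits.
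\end{lemma}

\begin{proof}
We have $\theta^{N_n}\geq\Delta_n$, and the orbit of $x$ is itself a certificate at $n$ of any depth $k$ with $2^{-k}<\Delta_n$. So $\un w$ is certified, and $N_n$ and $k_n$ are $O(1+|\log\Delta_n|)$.

In the special case, $N_n$, $k_n$ and $\ell(w_n)$ are bounded. Hence the windows have bounded length and $\ell(u_n)$ is bounded. The conclusion follows from Proposition \ref{p.cells}, \eqref{e.stop} and \eqref{e.counters}.

In the typical case $N_n=o(|n|)$, so Lemma \ref{l.slow} applies. As $k_n=o(|n|)$, only finitely many windows contain $0$. By invariance, $\un w\in\cY$ almost surely. For some $b$, the integers $m$ with $\#I_m\leq b$ have positive density, so there is one at distance $o(|n|)$ on each side of $n$. By monotonicity of the endpoints, $\#I_n=o(|n|)$. Finally, $\ell(w_n)=o(|n|)$ by Proposition \ref{p.cells} and \eqref{e.speed}.
\end{proof}

\subsection{Proof of the Main Theorem}

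Delete from $\mathscr G_2$ all edges and vertices that lie on no cycle, and let $\Sigma$ be the shift of the remaining graph. It is locally compact. It is also the union of its irreducible components, so periodic points are dense. By Lemma \ref{l.markov}, each $\un v\in\Sigma$ defines a sequence $\un w\in\cY$ to which Proposition \ref{p.shadowing} applies. Let $\pi(\un v)\in S$ be the point with itinerary $\un w$, and set
$$
r=\tau\circ\pi\in[c,1],\qquad\pi_r(\un v,t)=\vf^t(\pi(\un v)).
$$
Then $\pi\circ\sigma=H\circ\pi$, hence $\pi_r\circ\sigma_r^t=\vf^t\circ\pi_r$.

\medskip\noindent{\bf Part (1).}
Suppose that $\un v,\un v'$ agree on $[-n,n]$. The corresponding orbits $\un y,\un y'$ follow $\un w$ on $J(m)$ for all $|m|\leq n$. Start from $m_0=0$ and, as long as $|m_j|\leq n$, let $m_{j+1}\in J(m_j)$ realize the maximum in \eqref{e.jump}. If this never stops, then $y_0=y_0'$. Otherwise it stops at some $|m_j|>n$. There $|y_{m_j}-y'_{m_j}|\leq1$, $|t_{m_j}|\geq n\inf r$ and $\sum_{i<j}N_{m_i}\geq n$. Since $g$ is subadditive and non-decreasing,
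$$
|y_0-y_0'|\leq e^{-\chi n\inf r-g(n)}.
$$
On a cell, $\tau$ is $L$--Lipschitz and $d_M(y,y')/|X(y)|$ is at most a constant times $|y-y'|$. This proves (1), and with it the continuity of $r$ and $\pi_r$.

\medskip\noindent{\bf Part (3).}
The map $(y,t)\mapsto\vf^ty$ is injective on $\{y\in S,\,0\leq t<\tau(y)\}$. The point $\pi(\un v)$ determines $\un w$, because cells are disjoint. If $\un v$ is regular, then $\un w$ determines $\un v$ by Lemmas \ref{l.markov} and \ref{l.counters}. In particular, by the Lusin--Souslin theorem, $\pi_r[\Sigma_r^\#]$ is Borel and $\pi_r$ is a Borel isomorphism from $\Sigma_r^\#$ onto it.

\medskip\noindent{\bf Part (2).}
We may restrict attention to ergodic measures. If $\mu$ is $\chi$--hyperbolic, Lemmas \ref{l.counters} and \ref{l.lift} assign to almost every $x\in S$ a path of $\mathscr G_2$, measurably and equivariantly. By Poincar\'e recurrence, almost surely each vertex of this path recurs infinitely often in both directions. So the path belongs to $\Sigma^\#$, and its image under $\pi$ is $x$.

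Conversely, take an ergodic measure on $\Sigma$ and a typical $\un v$. Let $y=\pi(\un v)$ and $t_n=\tau_n(y)$. Lemma \ref{l.slow} applies, because $J(n)\subset W_n$. Given $e\in E\setminus\{0\}$, the conditions (E$_N$) provide integers $n_0=0$ and $n_{j+1}=n_j\pm N_{n_j}$ such that
\begin{equation}\label{e.growth}
|A^{n_j}(y)e|\geq32^je^{\chi|t_{n_j}|}|e|.
\end{equation}
Then $|n_j|\to\infty$, so $j\geq\gamma|n_j|\geq\gamma|t_{n_j}|$ for large $j$. Hence
$$
\limsup_{|n|\to\infty}\tfrac1{|t_n|}\log|A^n(y)e|\geq\chi+\gamma\log32>\chi.
$$
So $e$ is not in an Oseledets space with exponent in $[-\chi,\chi]$. Thus the projected measure is $\chi$--hyperbolic.

\medskip
For the last assertion of the Main Theorem, repeat the proof with $\mathscr G_1$ in place of $\mathscr G_2$. By Lemma \ref{l.markov}, $\un w$ then determines $\un v$ for every path. \qed

\medskip
Corollary \ref{c.bijection} follows from part (2) and the Borel isomorphism in part (3), since $\Sigma_r^\#$ carries all invariant probability measures and contains all closed orbits.

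\section{Homoclinic classes of measures}\label{s.homoclinic}

We now identify the irreducible components of the codings just built.

\defn{Homoclinic relation} Ergodic hyperbolic measures $\mu,\nu$ are {\em homoclinically related} if, for $\mu$--a.e. $x$ and $\nu$--a.e. $y$, the manifold $W^u(x)$ has a point of transverse intersection with $W^s(y)$, and $W^u(y)$ has one with $W^s(x)$.

\medskip
This is an equivalence relation, by the inclination lemma for Pesin manifolds. See \cite{BCS} for diffeomorphisms, and \cite[Prop. 10.1]{BCL} and \cite{LMN,BCLLY} for flows. We only need its transitivity, in the last paragraph of the proof below.

\begin{proof}[Proof of Theorem \ref{t.homoclinic}]
Suppose that $\mu,\nu$ lift to the same component. Take $\un v,\un v'$ typical for the two lifts, with images $x,y$. The component contains a path that joins the past of $\un v$ to the future of $\un v'$. Let $z$ be its image, indexed so that the itineraries of $z$ and $y$ agree for $n\geq0$.

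By Lemmas \ref{l.expansive} and \ref{l.slow}, $|H^nz-H^ny|\to0$ exponentially as $n\to+\infty$. Hence $\tau_n(z)-\tau_n(y)$ converges exponentially fast, and $z\in W^s(y)$. Likewise $z\in W^u(x)$. In particular, \eqref{e.speed} holds for $z$.

By (P2), a vector tangent to both manifolds at $z$ defines, modulo $\R X$, a vector $e\in E$ with $\sup_{n\in\Z}|A^n(z)e|<\infty$. Inequality \eqref{e.growth} is valid at every point of $\pi(\Sigma)$, so $e=0$. Thus $T_zW^u(x)\cap T_zW^s(y)=\R X$, and
$$
\dim W^u(x)+\dim W^s(y)\leq\dim M+1.
$$
The same holds with $x,y$ exchanged, and the two left hand sides add up to $2\dim M+2$. So both are equalities, and the intersections are transverse.

Conversely, let $\mu,\nu$ be homoclinically related. Choose a closed orbit in the component of each lift. Their images $p,q$ are $\chi$--hyperbolic. By the first part they are related to $\mu$ and $\nu$ respectively, hence to each other. So there are $\chi$--special orbits from $p$ to $q$ and from $q$ to $p$. By Lemma \ref{l.lift}, and because closed orbits have unique lifts, the graph contains paths in both directions between the cycles of $p$ and $q$. The edges of these paths lie on cycles, so they were not deleted. Therefore the two components coincide.
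\end{proof}

\section{Diffeomorphisms}\label{s.diffeo}

\begin{proof}[Proof of Theorem \ref{t.diffeo}]
Let $f$ be a $C^{1+\beta}$ diffeomorphism of $M$. We take $M_0=M$ with its original metric, restrict times to integers, and omit the direction $\R X$. Stable and unstable manifolds are saturated by $f$.

In Section \ref{s.separation}, take $\cD=M$, with geodesic balls and geodesic polygons. Only two steps used the flow. In Claim 3 of Lemma \ref{l.chain}, we now have $v_0=P^-v_0+P^+v_0$. In the proof of Theorem \ref{t.separation}(2), only $\alpha=0$ occurs. So we obtain open sets $O_m\subset M$ as in that theorem.

Fix a finite atlas of $2$--bi-Lipschitz charts, and take $m_0$ with $e^{-m_0}$ much smaller than its Lebesgue number. Assign to each point a chart containing a ball of uniform radius around it, using the same chart throughout each component of $O_{m_0}$. Put $S=M$, $H=f$ and $\tau\equiv1$, and let $h_y$ be $f$ read in the charts of $y$ and $fy$. Replace $\partial S$ by $M\setminus O_{m_0}$. Proposition \ref{p.section} is then immediate from Theorem \ref{t.separation}.

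In the definition of a good set, replace the continuity of $\tau$ by the condition $f(a)\subset O_{m_0}$. As $a$ is connected, this ensures that $H=h_y$ on $a$. In the proof of Proposition \ref{p.cells}, the sets $f^k(a)$, $|k|\leq N$, avoid $M\setminus O_{m_0}$, so each is read in a single chart. These are the only properties of the section that were used. Sections \ref{s.cells}--\ref{s.homoclinic} thus apply with $E=\R^{\dim M}$, after dropping the conditions on $|X|$.
\end{proof}

\section{Optimality}

In this last section we prove Theorem \ref{t.optimal}, using a horseshoe with a neutral fixed point.

\subsection{The example}

Let $R_0=[0,1]\times[0,\frac13]$ and $R_1=[0,1]\times[\frac23,1]$. Near $R_i$, define
$$
F(x,y)=(\psi_i(x),3y-2i),\qquad\psi_0(x)=\frac{x}{1+2x},\quad\psi_1(x)=\frac{x+2}3.
$$
These two embeddings preserve orientation and have disjoint images, so $F$ extends to a $C^\infty$ diffeomorphism of the sphere. Let $\vf$ be its suspension with roof $1$. A coding of $F$ suspends to a coding of $\vf$, so it is enough to treat the flow.

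The maximal invariant set of $R_0\cup R_1$ is conjugate to $\{0,1\}^\Z$. Let $\Omega$ be its suspension. An ergodic measure on $\Omega$ has vertical exponent $\log3$. Its horizontal exponent is the average of the continuous function $\log\psi_i'\leq0$, which equals $-\log3$ on $R_1$ and vanishes at the fixed point $0^\infty$.

\begin{lemma}\label{l.collapse}
For every H\"older coding of $\vf$ there is $\lambda_0>0$ with the following property. Suppose that $\pi(\un v)\in\Omega$, and that the forward averages of $\log\psi_i'$ along its orbit have a limit larger than $-\lambda_0$. If $v_n'=v_n$ for all large $n$, then $\pi(\un v')$ lies on the orbit of $\pi(\un v)$.
\end{lemma}

\begin{proof}
As $r$ and $\pi$ are H\"older and $r$ is bounded, there is $s\in\R$ with $d_M(\vf^t\pi(\un v),\vf^{t+s}\pi(\un v'))=O(e^{-\lambda_0t})$, where $\lambda_0>0$ depends only on the coding. These two points then have the same suspension coordinate and, for large $t$, the same vertical coordinate. If they were distinct, the mean value theorem would show that their horizontal distance has exponential rate equal to the limit in the statement. This is a contradiction.
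\end{proof}

\subsection{Proof of Theorem \ref{t.optimal}(1)}

Take a Bernoulli measure for which the symbol $1$ is so rare that the horizontal exponent belongs to $(-\lambda_0,0)$. Its suspension is hyperbolic, so a typical orbit contains a point $\pi(\un v)$ with $\un v\in\Sigma^\#$. The remote past of $\un v$ stays in one irreducible component. This component is not a single cycle, because a typical orbit is not backward asymptotic to a closed orbit. Hence uncountably many regular paths agree with $\un v$ for all large $n$. By Lemma \ref{l.collapse}, $\pi(\un v)$ has uncountably many preimages in $\Sigma_r^\#$. \qed

\subsection{Proof of Theorem \ref{t.optimal}(2)}

Assume that such a coding exists. Let $\mathcal M$ be the open set of invariant probability measures on $\Omega$ for which the symbol $1$ has frequency larger than $\frac12$. Its ergodic elements are $\frac12$--hyperbolic. Periodic measures are dense in $\mathcal M$, and ergodic measures are residual \cite{Sig}. By injectivity, each closed orbit in $\mathcal M$ lifts to a closed orbit.

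\medskip\noindent
{\sc Claim:} For every compact $Z\subset\Sigma_r$, the open set $\{\mu\in\mathcal M:\mu(\pi_r[Z])<\frac12\}$ is dense in $\mathcal M$.

\medskip
The space $\Sigma_r$ is an increasing union of compact sets. So the claim and Baire's theorem give an ergodic $\mu\in\mathcal M$ with $\mu(\pi_r[\Sigma_r])\leq\frac12$, which is the desired contradiction.

To prove the claim, let $\mathcal O$ be a closed orbit in $\mathcal M$, given by a word $q$. Let $\mathcal O_{k,l}$ be the closed orbit given by $q^l0^k$. For fixed $k$, its measure tends to that of $\mathcal O$ as $l\to\infty$, and we only consider $l$ so large that it belongs to $\mathcal M$.

Choose a compact neighborhood $V$ of the lift of $\mathcal O$, so small that every closed orbit meeting $V$ is in the irreducible component of that lift. By injectivity, the compact set $\pi_r[(Z\cup V)\setminus\operatorname{int}V]$ misses a neighborhood $U$ of $\mathcal O$. There is $t_0$, independent of $k$ and $l$, such that the arc of $\mathcal O_{k,l}$ corresponding to $q^l$ lies in $U$ once a time $t_0$ is removed from each end. The lift of this shortened arc avoids $\partial V$. So it is either contained in $V$, or disjoint from $V\cup Z$.

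Suppose that the first case occurs for arbitrarily large $k$. Then the final endpoints of these lifts accumulate at a point $(\un v,t)\in V$, whose image lies in $\Omega$ and has an itinerary ending in $0^\infty$. The path $\un v$ belongs to the irreducible component above, which is closed and contains more than one closed orbit. So uncountably many paths share the future of $\un v$, and Lemma \ref{l.collapse} contradicts injectivity.

Hence there is $k$ for which the second case holds for all large $l$. The proportion of time that $\mathcal O_{k,l}$ spends in $\pi_r[Z]$ then tends to zero as $l\to\infty$. This proves the claim. \qed

\appendix
\section{Standard proofs}\label{a.proofs}

\begin{proof}[Proof of Lemma \ref{l.metric}]
The function $|X|$ is Lipschitz for $d_M$, so $\log|X|$ is Lipschitz for $d$. Together with Gr\"onwall's inequality, this gives (G1). It also shows that $\exp_x$ is $(1+O(s))$--bi-Lipschitz on $\{\|v\|\leq s\}$, uniformly in $x$.

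In the chart $\exp_x$, passing from $|\cdot|$ to $\|\cdot\|$ is a homothety of ratio $1/|X(x)|$. It does not change the first derivative of a vector field or of a map. It multiplies the $\beta$--H\"older constant of that derivative by $|X(x)|^\beta$, and second derivatives by $|X(x)|$. These factors are bounded, and $|X(\vf^tx)|/|X(x)|$ is bounded away from $0$ and $\infty$ for $|t|\leq2$. So in the rescaled charts, $X$ and the maps $\vf^t$, $|t|\leq2$, are uniformly $C^{1+\beta}$, and the changes of charts are uniformly $C^2$. This gives (G2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.discs}]
Let $\rho$ be small. On the ball $\{\|v\|\leq200\rho\}$ of a rescaled chart, the field and the metric are within $O(\rho)$ of constants. A change between two such charts is within $O(\rho^2)$ of an affine isometry that matches the values of $X$ at the two centers.

Choose a maximal $\rho$--separated set $\{z_j\}$ in $(M_0,d)$. It is locally finite, and each $z_j$ has at most $n_0$ others within distance $100\rho$, where $n_0$ depends only on $\dim M$. Define successively
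$$
D_j=\exp_{z_j}\{s_jX(z_j)+u:\ u\perp X(z_j),\ \|u\|<6\rho\},\qquad s_j\in[0,\rho],
$$
with $u$ as coordinate. In the chart at $z_j$, each earlier disc with $d(z_i,z_j)\leq100\rho$ lies in a slab of width $O(\rho^2)$ orthogonal to $X(z_j)$. So $s_j$ can be chosen to keep $D_j$ at distance at least $c=\rho/10n_0$ from all earlier discs.

The flow has unit speed, and an orbit must leave the chart before it returns to the same disc. This gives the first half of (D2). Every point is within $\rho$ of some $z_j$, so it reaches $D_j(2\rho)$ at a time in $[-4\rho,4\rho]$. This gives the second half. Properties (D1), (D3) and (D4) follow from the uniform bounds in the previous proof and the implicit function theorem.
\end{proof}

\end{document}
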